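\documentclass[12pt]{amsart}
\usepackage[margin=25truemm]{geometry}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[colorlinks]{hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{problem}[theorem]{Problem}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\eps}{\varepsilon}
\newcommand{\vp}{\varphi}
\newcommand{\PP}{\mathbb P}
\newcommand{\cD}{\mathcal D}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Ric}{Ric}
\DeclareMathOperator{\Vol}{Vol}
\DeclareMathOperator*{\osc}{osc}

\begin{document}
\title[Smooth collapsing of the Chern-Ricci flow]{Smooth collapsing and Gromov-Hausdorff limits of the Chern-Ricci flow with semiample canonical bundle}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $X$ be a compact complex manifold of intermediate Kodaira dimension with semiample canonical bundle. We prove that the normalized Chern-Ricci flow from any Hermitian metric converges smoothly, away from the singular fibers of the Iitaka fibration, to a twisted K\"ahler-Einstein metric on the base. The rescaled fibers converge smoothly to Chern-Ricci flat metrics, and the Chern-Ricci curvature stays locally bounded. In Kodaira dimension one, and whenever there are no singular fibers, we also prove a diameter bound and Gromov-Hausdorff convergence to the canonical model. No K\"ahler assumption is made on the manifold or on the metric, even locally. The parabolic Schwarz lemma is replaced by an improvement of flatness on collapsing fibrations.
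\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

The long-time behavior of the K\"ahler-Ricci flow is well understood when the canonical bundle is semiample. In intermediate Kodaira dimension, the normalized flow collapses the Calabi-Yau fibers of the Iitaka fibration. Song and Tian \cite{ST12} identified the weak limit as a twisted K\"ahler-Einstein metric on the base. Away from the singular fibers, the convergence was shown to be uniform by Tosatti-Weinkove-Yang \cite{TWY18}, and smooth by Hein-Lee-Tosatti \cite{HLT25}, who built on \cite{HT25}. Diameter estimates are in \cite{GPSS24}, and Gromov-Hausdorff convergence was proved by Lee-Tosatti-Zhang \cite{LTZ26}.

The Hermitian counterpart is the normalized Chern-Ricci flow of Tosatti and Weinkove \cite{TW15},
\begin{equation}\label{flow}
\partial_t\omega=-\Ric^C(\omega)-\omega,\qquad\omega(0)=\omega_0,
\end{equation}
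where $\Ric^C(\omega)=-dd^c\log\omega^n$ and $dd^c=\sqrt{-1}\partial\bar\partial$. On minimal models of general type, Gill \cite{Gill13} proved smooth convergence outside the null locus. H.~Sun proved Gromov-Hausdorff convergence when $X$ is K\"ahler and $\omega_0$ is K\"ahler near that locus \cite{Sun26a}, and for all $\omega_0$ on surfaces \cite{Sun26b}.

Much less is known when the flow collapses. For Gauduchon metrics on non-K\"ahler elliptic surfaces, uniform convergence was proved in \cite{TWY15}, and smooth convergence for special initial metrics in \cite{AT23}. The following problem is posed for surfaces in \cite[Conjectures 4.2--4.4]{TW22} and raised in all dimensions in the introduction of \cite{Sun26a}.

\begin{problem}\label{prob}
Suppose that $K_X$ is semiample and $0<\kappa(X)<\dim X$. For a Hermitian metric $\omega_0$, does \eqref{flow} converge smoothly to a metric on the base away from the singular fibers? Does it converge in the Gromov-Hausdorff topology?
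\end{problem}

We answer the first question in full generality, and the second in Kodaira dimension one and for smooth fibrations.

Throughout, $X$ is a compact connected complex $n$-manifold, $K_X$ is semiample, $0<m=\kappa(X)<n$, and $k=n-m$. The flow exists for all time \cite{TW15}. For a suitable $\ell$, the system $|\ell K_X|$ defines a map $f:X\to Y\subset\PP^N$ with connected fibers $F_y$ onto a normal variety. Let $D\subset Y$ be the union of the singular locus and the critical values, and put $Y^\circ=Y\setminus D$, $X^\circ=f^{-1}(Y^\circ)$. Let $\omega_Y=\ell^{-1}\omega_{FS}|_Y$ and $\chi=f^*\omega_Y$, and fix a volume form $\Omega$ with $dd^c\log\Omega=\chi$. We identify objects on $Y$ with their pullbacks.

For $y\in Y^\circ$, by \cite{TW10} there are a unique metric $\omega_y=\omega_0|_{F_y}+dd^c\rho_y$ on $F_y$ and a unique number $b(y)$ such that
\begin{equation}\label{fiber}
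\omega_y^k\wedge\chi^m=e^{b(y)}\Omega\quad\text{along }F_y.
\end{equation}
The metric $\omega_y$ is Chern-Ricci flat. Our main result is the following.

\begin{theorem}\label{main}
Let $\omega_0$ be any Hermitian metric on $X$. There is a unique bounded $\omega_Y$-plurisubharmonic function $\psi$ with
\begin{equation}\label{base}
(\omega_Y+dd^c\psi)^m=e^{\psi-b}\omega_Y^m .
\end{equation}
The current $\omega_\infty=\omega_Y+dd^c\psi$ is a smooth K\"ahler metric on $Y^\circ$, and as $t\to\infty$:
\begin{enumerate}
\item $\omega(t)\to f^*\omega_\infty$ in $C^\infty_{loc}(X^\circ)$;
\item $e^t\omega(t)|_{F_y}\to\omega_y$ in $C^\infty(F_y)$, locally uniformly in $y\in Y^\circ$;
\item $|\Ric^C(\omega(t))+f^*\omega_\infty|_{\omega(t)}\to0$ locally uniformly on $X^\circ$. In particular, the Chern scalar curvature tends to $-m$ there.
\end{enumerate}
\end{theorem}

Our second result is global. Let $d_t$ be the distance of $\omega(t)$, and $d_\infty$ that of $(Y^\circ,\omega_\infty)$.

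\begin{theorem}\label{GH}
Assume in addition that $m=1$ or $D=\emptyset$. Then the completion of $(Y^\circ,d_\infty)$ is homeomorphic to $Y$, and
\[
\lim_{t\to\infty}\ \sup_{x,x'\in X}\big|d_t(x,x')-d_\infty(f(x),f(x'))\big|=0.
\]
In particular, $(X,\omega(t))$ has uniformly bounded diameter and converges to $(Y,d_\infty)$ in the Gromov-Hausdorff topology.
\end{theorem}

\begin{remark}
Equation \eqref{base} gives $\Ric(\omega_\infty)=-\omega_\infty+\big(\omega_Y+\Ric(\omega_Y)+dd^cb\big)$. If $\omega_0$ is K\"ahler, or is a Gauduchon metric on a surface, then $e^{-b}\omega_Y^m$ is a constant multiple of $f_*\Omega$, and $\omega_\infty$ is the metric of Song and Tian. So the theorems contain the convergence assertions of \cite[Conjectures 4.2--4.4]{TW22}. They also reprove the smooth convergence and the Ricci bound of \cite{HLT25}, though not its asymptotic expansion. In general $\omega_\infty$ depends on $\omega_0$.
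\end{remark}

\begin{remark}
We do not treat the bound on the full curvature tensor included in those conjectures. When $m\ge2$ and $D\neq\emptyset$, we prove no diameter bound, and the second question of Problem \ref{prob} is not settled here.
\end{remark}

The K\"ahler proofs start from the parabolic Schwarz lemma, whose absence in the Hermitian case is singled out as a main obstacle in \cite{TW22}. In \cite{Sun26a} it is recovered from the local K\"ahler assumption. We do not use it. Instead, we show that locally uniform convergence of the potentials already forces smooth convergence.

The first step follows the small perturbation method of Savin \cite{Sav07}, run through all scales between $1$ and the size $e^{-t/2}$ of the fibers, as in the compactness method of homogenization \cite{AL87}. At these scales the potential is approximated by polynomials on the base. The needed compactness comes from an oscillation estimate that is uniform in the collapse. Its proof uses only the maximum principle, so torsion never appears. The second step is an $L^2$ estimate, again uniform in the collapse, which can be differentiated in fixed coordinates and gives all higher derivatives.

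Two further difficulties are specific to Hermitian metrics. The bound on the potential cannot be based on cohomology, and we obtain it by transplanting subsolutions from $\PP^m\times\PP^k$. Also, we have no control on the derivatives of $b$ near $D$, so the smoothness of $\psi$ needs a separate argument.

The paper is organized as follows. Section 2 bounds the potential, and Section 3 studies its limit. Section 4 contains the oscillation estimate, and Section 5 the improvement of flatness. Theorem \ref{main} is proved in Section 6, and Theorem \ref{GH} in Section 7.

\section{Preliminary estimates for the Chern-Ricci flow}

Constants $C,c>0$ are independent of $t$ and may change from line to line. We abbreviate plurisubharmonic to psh. Put $\eps=e^{-t}$ and $\hat\omega_t=(1-\eps)\chi+\eps\omega_0$. Then $\omega=\hat\omega_t+dd^c\vp$, where
\begin{equation}\label{pma}
\dot\vp+\vp=\log\frac{(\hat\omega_t+dd^c\vp)^n}{\binom nm\eps^k\Omega},\qquad\vp(0)=0.
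\end{equation}
Normalize $\rho_y$ by $\int_{F_y}\rho_y\,\omega_0^k=0$. By the implicit function theorem, the $\rho_y$ form a smooth function $\rho$ on $X^\circ$, and $b$ is smooth on $Y^\circ$.

For a positive $(1,1)$-current $T$, not necessarily closed, we write $T^n\ge\nu$ if the absolutely continuous part of $T$ satisfies this inequality almost everywhere. For closed $T$ with continuous potentials, this follows from the inequality in the sense of Bedford and Taylor \cite{GLZ19}. In coordinates it amounts to the linear inequalities $\tr_QT\ge n\nu^{1/n}$, for all constant $Q>0$ with $\det Q=1$. Hence, if $T=\theta+dd^cv$ with $\theta,v,\nu$ continuous,
\begin{equation}\label{visc}
(\theta+dd^c\phi)^n\ge\nu\quad\text{wherever a smooth function $\phi$ touches $v$ from above.}
\end{equation}

Let $\alpha,\beta$ be the Fubini-Study forms of the factors of $\PP^m\times\PP^k$, scaled so that $dV=\alpha^m\wedge\beta^k$ has mass one.

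\begin{lemma}\label{product}
Let $0\le G\in L^p(dV)$ with $p>1$. For every $\eps\in(0,1]$ there are a continuous $\alpha$-psh function $\Psi$ on $\PP^m$ and a continuous function $\Theta$ on $\PP^m\times\PP^k$ such that $|\Psi|+|\Theta|\le C$ and
\[
T:=\alpha+\eps\beta+dd^c(\Psi+\eps\Theta)\ge0,\qquad T^n\ge c\,\eps^kG\,dV.
\]
The constants do not depend on $\eps$.
\end{lemma}

\begin{proof}
Assume $\|G\|_p=1$ and fix $q\in(1,p)$. Given $H\ge0$ with $\|H\|_q\le1$, solve the Monge-Amp\`ere equation in the class of $\alpha+\eps\beta$ with density proportional to $1+H$. By \cite{Kol98} and the uniform estimate of \cite{EGZ08,DP10}, we get a continuous $v$ with
\[
-C\le v\le0,\qquad(\alpha+\eps\beta+dd^cv)^n\ge c\,\eps^kH\,dV.
\]
The function $\bar v=\max_{\PP^k}v$ is $\alpha$-psh. On each fiber, $(v-\bar v)/\eps$ is $\beta$-psh with maximum $0$. Skoda's theorem gives $\Vol\{v\le\bar v-\eps s\}\le Ce^{-cs}$.

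Let $S_0=\PP^m\times\PP^k$. Given $S_j$ with $\|G1_{S_j}\|_q\le2^{-nj}$, let $v_j$ be the function attached to $H=2^{nj}G1_{S_j}$, and put
\[
S_{j+1}=S_j\cap\{v_j\le\bar v_j-\eps A(j+1)\},\qquad v_j'=\max\{v_j,\bar v_j-\eps A(j+1)\}.
\]
For a large fixed $A$, H\"older's inequality gives $\|G1_{S_{j+1}}\|_q\le2^{-n(j+1)}$, so the induction continues. Define
\[
\Psi=\sum_j2^{-j-1}\bar v_j,\qquad\Psi+\eps\Theta=\sum_j2^{-j-1}v_j'.
\]
Both $\Psi$ and $\Theta$ are uniformly bounded. Near $S_j\setminus S_{j+1}$ we have $v_j'=v_j$, so $T^n\ge2^{-n}c\,\eps^kG\,dV$ on that set. These sets cover almost every point.
\end{proof}

We patch local subsolutions by taking maxima, as Guedj and Lu \cite{GL23} do in the non-collapsed case.

\begin{proposition}\label{sub}
For every $\eps\in(0,1]$ there is a continuous $(\chi+\eps\omega_0)$-psh function $v$ with $-C\le v\le0$ and $(\chi+\eps\omega_0+dd^cv)^n\ge c\,\eps^k\Omega$. Moreover, $e^{-b}\in L^p(Y,\omega_Y^m)$ for some $p>1$.
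\end{proposition}

\begin{proof}
Let $g:Y\to\PP^m$ be a finite linear projection, so that $g^*\alpha\le C\omega_Y$. Take coordinate balls $U'\Subset U\subset X$. Since $g\circ f$ has generic rank $m$, we can choose $k$ of the coordinates, denoted $w$, so that $\Pi=(g\circ f,w):U\to\PP^m\times\PP^k$ is generically of maximal rank. Write $\Pi^*dV=J\Omega$, and set
\[
G(\xi)=\sup\{1/J(x):x\in U',\ \Pi(x)=\xi,\ J(x)\ne0\},
\]
with $G(\xi)=0$ if there is no such $x$. By the area formula, $\int G^pdV\le\int_{U'}J^{1-p}\Omega$. This is finite for $p$ close to $1$, because $J$ is comparable to the squared modulus of a holomorphic function. Lemma \ref{product} gives $(\Pi^*T)^n\ge c\,\eps^k\Omega$ on $U'$.

Say $|\Theta|\le A$, and let $\zeta\in C_c^\infty(U)$ equal $1$ on $U'$. The function
\begin{equation}\label{patch}
v_U=\Psi\circ g\circ f+\eps\max\{\Theta\circ\Pi+(2A+2)(\zeta-1),\,-A-1\}
\end{equation}
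extends to $X$ by its second branch. The current $C(\chi+\eps\omega_0)+dd^cv_U$ is positive on $X$ and dominates $\Pi^*T$ on $U'$. Cover $X$ by finitely many $U'$. A small multiple of $\sum v_U$, minus a constant, is the required $v$.

For the last assertion, let $h=1+\sum_U\|G_U\|_{L^p(\PP^k)}$, which lies in $L^p(\PP^m)$. Fix a generic $y\in Y^\circ$ and write $h=h(g(y))$. By \cite{Kol98} there is a continuous $\beta$-psh function on $\PP^k$, uniformly bounded, whose Monge-Amp\`ere measure is at least $c\,h^{-1}G_U(g(y),\cdot)\beta^k$. Pull it back by $w$ and patch as in \eqref{patch}. We obtain a continuous $\omega_0$-psh function $v$ on $F_y$ with
\[
(\omega_0+dd^cv)^k\wedge(g^*\alpha)^m\ge c\,h^{-1}\Omega\quad\text{along }F_y.
\]
Apply \eqref{visc} on $F_y$ at a maximum of $v-\rho_y$. By \eqref{fiber}, $e^{-b}\omega_Y^m\le Cg^*(h\alpha^m)$. Since $g^*\alpha^m\le C\omega_Y^m$, it follows that $\int e^{-pb}\omega_Y^m\le C\int h^p\alpha^m<\infty$.
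\end{proof}

\begin{proposition}\label{C0}
We have $|\vp|+|\dot\vp|\le C$ and $\ddot\vp\le C$. In particular, $\omega^n\le C\eps^k\Omega$.
\end{proposition}

\begin{proof}
Since $\hat\omega_t^n\le C\eps^k\Omega$, the maximum principle gives $\vp\le C$. For $t\in[j,j+1]$ with $j\ge1$, we have $\hat\omega_t\ge\frac12(\chi+e^{-j-1}\omega_0)$. Let $v$ be given by Proposition \ref{sub} for the parameter $e^{-j-1}$. By \eqref{visc}, $\dot\vp+\vp\ge-C$ at each spatial minimum of $\vp-v/2$. Hence
\[
\min\vp(t)\ge e^{j-t}\min\vp(j)-C\qquad(j\le t\le j+1),
\]
and iteration gives $\vp\ge-C$.

The Chern scalar curvature satisfies $(\partial_t-\Delta_\omega)S_C=|\Ric^C|^2+S_C$, so $S_C\ge-C$. Thus $\partial_t(\dot\vp+\vp)=-S_C-m\le C$. The averages of $\dot\vp+\vp$ over unit time intervals are bounded, so $\dot\vp+\vp$ is itself bounded. The assertions follow.
\end{proof}

\section{Regularity of the limit}

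Work on a projective resolution of $Y$ which is an isomorphism over $Y^\circ$. By Proposition \ref{sub} and \cite[Theorem 4.1]{EGZ09}, equation \eqref{base} has a unique bounded solution $\psi$. By \cite[Theorem D]{DDGHKZ}, $\psi$ is locally H\"older continuous on $Y^\circ$, with an exponent $\gamma_0\in(0,1)$ that does not depend on the compact subset.

Related regularity theorems are in \cite{DL17,GM26}. We give a proof that uses nothing about the derivatives of $b$ near $D$. It relies on the Kiselman-Legendre transform, as in \cite{DDGHKZ}, and on the following result of Li-Li-Zhang \cite[Theorem 1.2]{LLZ18}: a psh weak solution of $\det(w_{i\bar j})=F$ with $0<F\in C^{1/2}$ is $C^{2,1/2}$, provided it is $C^{1,s}$ for some $s<1$ sufficiently close to $1$.

\begin{proposition}\label{reg}
$\omega_\infty$ is a smooth K\"ahler metric on $Y^\circ$.
\end{proposition}

\begin{proof}
Fix $y_0\in Y^\circ$. Choose $s\in H^0(Y,\mathcal O(j))$ such that $W=\{s\ne0\}$ contains $y_0$, lies in $Y^\circ$, and admits a local biholomorphism $z:W\to\mathbb C^m$. Small translations are then defined on compact subsets of $W$. For a suitable constant $C$, the function $w=\psi-(j\ell)^{-1}\log|s|^2+C$ is a nonnegative psh exhaustion of $W$. It solves
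\[
\det(w_{i\bar j})=e^{w+H},\qquad H\in C^\infty(W).
\]
Let $\mu$ be a radial, radially decreasing mollifier, positive exactly on the unit ball. Put
\[
\Phi(z,\tau)=\int w(z+e^\tau a)\mu(a)\,da,\qquad r=e^\tau .
\]
This is smooth, convex and nondecreasing in $\tau$, and $\Phi\ge w$. Write $\Delta=\sum\partial_i\partial_{\bar i}$. The divergence theorem gives
\begin{equation}\label{dtau}
\partial_\tau\Phi=4r^2\int(\Delta w)(z+ra)\tilde\mu(a)\,da\le4r^2\Delta\Phi,\qquad\tilde\mu(a)=\int_{|a|}^1\sigma\mu(\sigma)\,d\sigma .
\end{equation}

\textbf{Step 1.} Fix a large $R$. We work near $W_R=\{w\le R\}$, and $C_R$ denotes constants depending on $R$. Let $h>0$ be small depending on $R$, and put
\[
L=\log(1/h),\qquad K=L^m,\qquad\delta=\frac{2hL}{\gamma_0R},\qquad
V(z)=\min_{r\le\sqrt h}\Big\{\Phi+Kr^2+h\log\frac{\sqrt h}r\Big\}.
\]
The expression in braces is strictly convex in $\tau$. Its minimizer $\tau(z)$ is determined by
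\begin{equation}\label{crit}
\partial_\tau\Phi+2Kr^2=h,
\end{equation}
so $\tau(z)$ and $V$ are smooth. Testing with $r=h^{1/\gamma_0}$ gives $0\le V-w\le hL/\gamma_0+C_Rh$.

Fix $z_0$, and let $\lambda$ be a holomorphic affine function with $\operatorname{Re}\lambda=\tau(z)+O(|z-z_0|^2)$. Replacing $\tau(z)$ by $\operatorname{Re}\lambda$ changes $V$ by $O(|z-z_0|^4)$. Hence the complex Hessian of $V$ at $z_0$ is $A=B+Kpp^*$, where $p=\partial e^\lambda(z_0)$ and $B$ is the complex Hessian at $z_0$ of
\[
\int w(T_az)\mu(a)\,da,\qquad T_az=z+e^{\lambda(z)}a .
\]
The maps $T_a$ are holomorphic, with derivative $I+a\otimes p$ at $z_0$. By the concavity of $\det^{1/m}$ and Jensen's inequality,
\begin{equation}\label{detA}
\log\det A\ge\log\det B\ge\int\big((w+H)(T_az_0)+\log|1+p\cdot a|^2\big)\mu\,da\ge\Phi+H-C_Rh .
\end{equation}
Here we used that $\log|1+p\cdot a|$ is psh in $a$, and that $r^2\le h$.

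\textbf{Step 2.} We claim that $\Xi=(1-\delta)V+h|z|^2-w$ is at most $(2m+1)\delta$ on $W_R$. Where $w=R$, we have $\Xi\le hL/\gamma_0+C_Rh-\delta R<0$. So we may assume that the maximum is attained at a point $z_0$ with $w(z_0)<R$. The comparison principle gives, at $z_0$,
\[
e^{w+H}\ge\det\big((1-\delta)A+hI\big)\ge(1-\delta)^m(1+h\tr A^{-1})\det A .
\]
Combine this with \eqref{detA} and $h=o(\delta)$. We get
\[
\Phi-w\le2m\delta,\qquad\tr A^{-1}\le C_RL,\qquad\det A\le C_R,
\]
and therefore $\tr A\le C_RL^{m-1}$. Since $K|p|^2\le\tr A$, we have $|p|\le1/2$. The singular values of $I+a\otimes p$ are then at least $1/2$, so $\Delta\Phi\le4\tr B\le C_RL^{m-1}$. Now \eqref{dtau} and \eqref{crit} give $h\le3Kr^2$. Thus
\[
V-w\le2m\delta+h+\tfrac12h\log(3K)=2m\delta+o(\delta)\quad\text{at }z_0,
\]
which proves the claim.

\textbf{Step 3.} On a fixed neighborhood of $y_0$ we obtain $V-w\le C\delta$, with $C$ independent of $R$. Now $V-w$ is the sum of the nonnegative terms $\Phi-w$, $Kr^2$ and $h\log(\sqrt h/r)$. So the minimizing radius is at least $r_h=h^{1/2+C'/R}$, and by monotonicity $\Phi(\cdot,\log r_h)-w\le C\delta$. Since $R$ is arbitrary, for every $\gamma\in(0,1)$ and all small $r$ we have
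\[
\Phi(\cdot,\log r)-w\le r^{2-\gamma}\quad\text{near }y_0 .
\]
By convexity in $\tau$ and the identity in \eqref{dtau}, the mass of $\Delta w$ on balls of radius $r$ is $O(r^{2m-\gamma})$. The Newtonian potential of such a measure is $C^{1,1-\gamma}$. The theorem of \cite{LLZ18} and Schauder theory show that $w$ is smooth, and the equation makes it strictly psh.
\end{proof}

On $X^\circ$ put $\eta=\omega_0-\chi+dd^c\rho$ and $u=\vp-\psi-\eps\rho$. Then $\eta|_{F_y}=\omega_y$, and \eqref{fiber}, \eqref{base} and \eqref{pma} give
\begin{equation}\label{ueq}
\omega=\omega_\infty+\eps\eta+dd^cu,\qquad
\dot u+u=\log\frac{(\omega_\infty+\eps\eta+dd^cu)^n}{\binom nm\eps^k\omega_\infty^m\wedge\eta^k}.
\end{equation}
Over a compact subset of $Y^\circ$, let $\alpha$ be a $(1,1)$-form on the base uniformly equivalent to $\omega_\infty$. For small $\eps$, the form $\alpha+\eps\eta$ is uniformly equivalent to $\chi+\eps\omega_0$, and
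\begin{equation}\label{det}
(\alpha+\eps\eta)^n=(1+O(\eps))\tbinom nm\eps^k\alpha^m\wedge\eta^k .
\end{equation}
The next proof is the barrier argument of \cite{ST12}.

\begin{proposition}\label{unif}
$u\to0$ locally uniformly on $X^\circ$, and $\ddot u$ is locally uniformly bounded above.
\end{proposition}

\begin{proof}
Let sections $s_i$ of $\mathcal O(j)$ cut out $D$, and put $\sigma=(j\ell)^{-1}\log\sum|s_i|^2-\psi$. Then $\sigma\le C$, $\sigma\to-\infty$ along $D$, and $dd^c\sigma\ge-\omega_\infty$. Fix a small $\delta>0$, and let $A=\sup|\vp-\psi|+1$. For large $t$, we have $u+\delta\sigma\le0\le u-\delta\sigma$ on the boundary of the compact set $\{\sigma\ge-A/\delta\}\subset X^\circ$.

At an interior spatial maximum of $u+\delta\sigma$, we have $\omega\le(1+\delta)\omega_\infty+\eps\eta$. So $\dot u+u\le C\delta$ there for large $t$, by \eqref{det}. Hence $\limsup_t\max(u+\delta\sigma)\le C\delta$. In the same way, $\liminf_t\min(u-\delta\sigma)\ge-C\delta$. Let $\delta\to0$. The last assertion follows from $\ddot u=\ddot\vp-\eps\rho$.
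\end{proof}

\section{Elliptic tools}

We use the Alexandrov-Bakelman-Pucci argument in the form of \cite{Sav07}.

\begin{lemma}\label{abp}
Let $v$ be semiconcave on $\overline B_R(x_0)\subset\mathbb R^d$, let $a,M>0$, and assume $v\ge v(x_0)-aR^2/16$. Suppose that $\Delta v\le Ma$ at almost every point where $D^2v\ge-2aI$. Let $\Gamma$ be the set of points at which $v+a|\cdot-\xi|^2$ attains its minimum for some $\xi\in\overline B_{R/4}(x_0)$. Then these minima are at most $v(x_0)+aR^2/16$, and
\[
\Gamma\subset B_{3R/4}(x_0),\qquad|\Gamma|\ge c_d(1+M)^{-d}R^d.
\]
\end{lemma}

\begin{proof}
Comparison with $x_0$ bounds the minimum and gives $|x-\xi|^2\le R^2/8$ at a minimum point $x$. On $\Gamma$, the map $x\mapsto\xi=x+\nabla v/(2a)$ is Lipschitz, with Jacobian at most $(1+M)^d$. Apply the area formula.
\end{proof}

Until the end of Section 6, we fix coordinate balls $B'\Subset B\Subset Y^\circ$, and constants may depend on them. Write $T_r(y)=f^{-1}(B_r(y))$. Each point of $f^{-1}(B)$ is the center of a chart of fixed size with holomorphic coordinates $(y,z)$. In the coordinates $(y,\sqrt\eps z)$, the metric $\chi+\eps\omega_0$ is uniformly equivalent to the Euclidean metric.

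\begin{lemma}\label{osc}
There is $\theta\in(0,1/64)$ with the following property. Let $\tilde\omega=\alpha+\eps\eta$, where $\alpha$ is a form on $B$ with $\frac12\omega_\infty\le\alpha\le2\omega_\infty$. Let $B_r(y_0)\subset B$, $\sqrt\eps\le\theta r$ and $0<a\le\theta$. Suppose that $w$ is smooth and that, on $T_r(y_0)$,
\[
\tilde\omega+dd^cw>0,\qquad\Big|\log\frac{(\tilde\omega+dd^cw)^n}{\tilde\omega^n}\Big|\le\theta a,\qquad0\le w\le ar^2 .
\]
Then $\osc_{T_{r/8}(y_0)}w\le(1-\theta)ar^2$.
\end{lemma}

\begin{proof}
Constants in this proof do not depend on $\theta$. If the conclusion fails, there are $x_\pm\in T_{r/8}(y_0)$ with $w(x_-)\le\theta ar^2$ and $w(x_+)\ge(1-\theta)ar^2$. Let $e(y)$ be the proportion of the volume of $T_{\sqrt\eps}(y)$ on which $w\le ar^2/2$. The next two claims contradict each other when $\theta$ is small.

\textbf{Claim 1.} \emph{$e\ge c$ on a subset of $B_{r/2}(y_0)$ of measure at least $cr^{2m}$.}

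The upper bound on the determinant shows that, at any point,
\begin{equation}\label{twosided}
dd^cw\ge-Ca\,\tilde\omega\quad\Longrightarrow\quad dd^cw\le C'a\,\tilde\omega .
\end{equation}
The function $\underline w(y)=\min_{F_y}w$ is semiconcave, since $f$ is smoothly trivial over $B$. Suppose that a quadratic polynomial $q$ with $D^2q\ge-3aI$ touches $\underline w$ from below. Then $dd^cw\ge dd^cq$ at a point of the corresponding fiber, and \eqref{twosided} gives $\Delta q\le Ca$. So Lemma \ref{abp} applies to $\underline w$ on $B_{r/2}(f(x_-))$. It yields a set $\Gamma\subset B_{r/2}(y_0)$ with $|\Gamma|\ge cr^{2m}$.

Let $y\in\Gamma$, with vertex $\xi$. The function $w'=w+a|f-\xi|^2$ attains its minimum over $T_{r/2}(f(x_-))$ at some $x\in F_y$, and $w'(x)\le(\theta+1/64)ar^2$. Apply Lemma \ref{abp} again, now to $w'$ on the ball of radius $c\sqrt\eps$ about $x$ in the coordinates $(y,\sqrt\eps z)$. Its hypothesis holds by \eqref{twosided}. On a definite proportion of $T_{\sqrt\eps}(y)$ we get $w\le w'\le w'(x)+a\eps\le ar^2/2$.

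\textbf{Claim 2.} \emph{$e\le C\theta^c$ on $B_{r/2}(y_0)$, outside a set of measure at most $C\theta^cr^{2m}$.}

Let $v=ar^2-w\ge0$. By the concavity of $\log\det$, we have $\Delta_{\tilde\omega}v\le\theta a$. On functions from the base, $\Delta_{\tilde\omega}$ is uniformly elliptic and has no lower order terms. So $\underline v=\min_{F_y}v$ is a viscosity supersolution of a Pucci equation with right side $\theta a$. Also $\underline v(f(x_+))\le\theta ar^2$. The weak Harnack inequality \cite[Theorem 4.8]{CC95} gives $\underline v\le\sqrt\theta ar^2$ on $B_{r/2}(y_0)$, outside a set of measure $C\theta^cr^{2m}$.

Take $y$ outside this set. Since the fibers are connected, $T_{\sqrt\eps}(y)$ is covered by a chain of boundedly many balls of radius $c\sqrt\eps$ in the coordinates $(y,\sqrt\eps z)$. Apply the weak Harnack inequality to $v$ along the chain. For some $p_0>0$, the $L^{p_0}$ mean of $v$ on $T_{\sqrt\eps}(y)$ is at most $C(\underline v(y)+\theta a\eps)\le C\sqrt\theta ar^2$. Hence $e(y)\le C\theta^{p_0/2}$.
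\end{proof}

\section{Improvement of flatness}

Fix $y_0\in B'$ and a time $t_0$. Put $\eps_0=e^{-t_0}$ and $Q_r=T_r(y_0)\times[t_0-r^2,t_0+r^2]$. We consider polynomials $P=P_0(y-y_0)+p(t-t_0)$ with $\deg P_0\le2$, and let $\|P\|$ be the largest absolute value of a coefficient. Call $P$ \emph{admissible} if
\[
\dot P+P=\log\frac{(\omega_\infty+dd^cP)^m}{\omega_\infty^m}\quad\text{at }(y_0,t_0).
\]

\begin{lemma}\label{flat}
There are $\lambda\in(0,1/2)$, $C_0$ and $a_0\in(0,1)$, independent of $(y_0,t_0)$, with the following property. Suppose that $P$ is admissible and
\[
\|P\|\le a_0,\qquad a\le a_0,\qquad\frac{\sqrt{\eps_0}}{\lambda a_0}\le r\le a_0a,\qquad|u-P|\le ar^2\ \text{on }Q_r .
\]
Then there is an admissible $P'$ with $\|P'-P\|\le C_0a$ and $|u-P'|\le\frac a2(\lambda r)^2$ on $Q_{\lambda r}$.
\end{lemma}

\begin{proof}
The constants $\lambda$ and $C_0$ will depend only on interior estimates for the heat equations with the constant coefficients $\omega_\infty(y)$, $y\in\overline{B'}$. Suppose that the lemma fails along a sequence with $a_0\to0$. Then $a$, $\|P\|$, $r/a$ and $\sqrt{\eps_0}/r$ tend to zero, and we may assume $y_0\to y_*$.

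Put $w=u-P$ and $\tilde\omega=\omega_\infty+dd^cP+\eps\eta$. By \eqref{ueq}, \eqref{det} and admissibility,
\begin{equation}\label{weq}
\log\frac{(\tilde\omega+dd^cw)^n}{\tilde\omega^n}=\dot w+O(r)\quad\text{on }Q_r .
\end{equation}
Since $\ddot w\le C$ and $|w|\le ar^2$, Taylor's formula with increments $\pm r^2/2$ gives $|\dot w|\le4a+Cr^2\le5a$ for $|t-t_0|\le r^2/2$. At these times, the left side of \eqref{weq} is at most $6a$ in absolute value.

Let $y\in B_{r/2}(y_0)$. Apply Lemma \ref{osc} successively on the radii $8^{-j}r/2$, with $a$ replaced by $6\theta^{-1}(64(1-\theta))^ja$. For each fixed $j$, far enough along the sequence,
\[
\osc_{T_{8^{-j}r/2}(y)}w\le C(1-\theta)^jar^2 .
\]
Use the rescaled variables $\hat y=(y-y_0)/r$ and $s=(t-t_0)/r^2$. The functions $w/(ar^2)$ are asymptotically equicontinuous, and their oscillation on the fibers tends to zero. A subsequence converges uniformly to a continuous function $w_*(\hat y,s)$ on $B_{1/2}\times[-\frac12,\frac12]$, with $|w_*|\le1$.

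Suppose that a smooth $q(\hat y,s)$ touches $w_*$ strictly from above at an interior point. Then $w-ar^2q$ has a local maximum over nearby points. There, \eqref{weq} and \eqref{det} give
\[
a\,q_s\le\log\frac{(\tilde\omega+ar^2dd^cq)^n}{\tilde\omega^n}+O(r)=a\,\Delta_*q+o(a),
\]
where $\Delta_*$ is the Laplacian in $\hat y$ with coefficients $\omega_\infty(y_*)$. The reverse inequality holds for functions touching from below. Hence $\partial_sw_*=\Delta_*w_*$.

Now let $q$ be the Taylor polynomial of $w_*$ at the origin, of parabolic degree two. It has bounded coefficients and satisfies $q_s=\Delta_*q$. Moreover $|w_*-q|\le C\lambda^3$ on $B_\lambda\times[-\lambda^2,\lambda^2]$, and we fix $\lambda$ with $C\lambda\le1/4$. The polynomial $P+ar^2q$ fails to be admissible by $o(a)$. Changing its coefficient of $t-t_0$ by this amount gives a polynomial $P'$ as in the lemma, which is a contradiction.
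\end{proof}

Fix a smooth trivialization $f^{-1}(B)\cong B\times F$. Let $\nabla$ stand for the real coordinate fields of $B$, and $Z$ for a finite family of vector fields spanning $TF$. Define
\[
\cD w=\big(\dot w,\ \nabla^2w,\ \eps^{-1/2}\nabla Zw,\ \eps^{-1}Z^2w,\ \eps^{-1}Zw\big).
\]

\begin{proposition}\label{C2}
$\cD u\to0$ uniformly over $B'$ as $t\to\infty$.
\end{proposition}

\begin{proof}
Fix $a\le a_0/(2C_0+1)$ and put $r_0=a_0a$. By Proposition \ref{unif}, $|u|\le ar_0^2$ on $Q_{r_0}$ for all $y_0\in B'$, once $t_0$ is large. Start from $P=0$ and apply Lemma \ref{flat} with the parameters $(2^{-j}a,\lambda^jr_0)$ for as long as the lower bound on the radius holds. The number of steps tends to infinity with $t_0$, and the final radius lies between $\sqrt{\eps_0}$ and $C\sqrt{\eps_0}$. We obtain an admissible $P$ with
\[
\|P\|\le2C_0a,\qquad|u-P|=o(\eps_0)\quad\text{on }Q_{\sqrt{\eps_0}} .
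\]

Near any point of $F_{y_0}$, use the variables $(y-y_0)/\sqrt{\eps_0}$, $z$ and $s=(t-t_0)/\eps_0$. On a cylinder of fixed size, $v=(u-P)/\eps_0$ tends uniformly to zero and solves
\[
\partial_sv+\eps_0v=\log\frac{\det(\tilde g_{i\bar j}+v_{i\bar j})}{\det\tilde g_{i\bar j}}+E .
\]
Here $\tilde g=\eps_0^{-1}(\omega_\infty+dd^cP+\eps\eta)$ is uniformly positive and bounded in $C^\infty$. By admissibility and \eqref{det}, $E\to0$ in $C^\infty$. This equation has a solution $v_0$ tending to zero in $C^\infty$: cut off the data, and solve on a torus with zero initial value by the implicit function theorem.

We now use the parabolic small perturbation theorem of Y.~Wang \cite[Corollary 1.2]{Wang13}. If an equation is smooth and uniformly parabolic near a smooth solution $v_0$, then every solution that is sufficiently close to $v_0$ in $L^\infty$ satisfies an interior $C^{2,1/2}$ bound. By interpolation, $v\to0$ in the parabolic $C^2$ norm on a smaller cylinder. Scaling back gives $|\cD(u-P)|\to0$ on $F_{y_0}\times\{t_0\}$, uniformly in $y_0$. Since $|\cD P|\le Ca$ and $a$ is arbitrarily small, the proposition follows.
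\end{proof}

\section{Higher order estimates}

Call a function of $(t,y,x)\in[1,\infty)\times B\times F$ \emph{regular} if it is bounded together with all its derivatives. For example, $\sqrt\eps$ is regular. Choose smooth $(1,0)$-lifts $h_i$ of $\partial/\partial y_i$, and local vertical $(1,0)$-frames $e_a$. We write forms in the frame $(h_i,\eps^{-1/2}e_a)$.

In this frame, $\omega_\infty+\eps\eta$ is the block diagonal matrix $(\omega_\infty,\omega_y)$ plus $\sqrt\eps$ times a regular matrix. For $(1,0)$-fields we have
\[
\partial\bar\partial w(V,\overline W)=V\overline Ww-[V,\overline W]^{0,1}w,
\]
and all brackets of the frame fields and their conjugates are vertical. So the entries of $dd^cw$ are linear in $\cD w$, with regular coefficients. The vertical block is $\eps^{-1}dd^c(w|_{F_y})$. The horizontal block is $w_{y_i\bar y_j}$ plus $\sqrt\eps$ times a regular combination of $\cD w$.

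Let $\Delta_y$ be the Chern Laplacian of $\omega_y$, and let $\Delta_{\omega_\infty}$ act on the variables of $B$. For large $t$, equation \eqref{ueq} takes the form
\begin{equation}\label{lin}
\mathcal Lu=\mathcal R:=-u+\eps E+\mathcal N(\cD u),\qquad\mathcal L=\partial_t-\Delta_{\omega_\infty}-\eps^{-1}\Delta_y .
\end{equation}
Here $E$ is regular, and $\mathcal N(\xi)$ is regular in $(t,y,x,\xi)$ for small $\xi$. Moreover $\mathcal N(0)=0$, and $D_\xi\mathcal N(0)$ is $\sqrt\eps$ times a regular function. Sobolev norms $H^j$ below refer to a fixed product metric in $(t,y,x)$, and $\|\cdot\|$ is the $L^2$ norm.

\begin{lemma}\label{L2}
For $w$ smooth with compact support in $(t_0-1,t_0+1)\times B'\times F$,
\[
\|\cD w\|_{H^j}\le C_j\big(\|\mathcal Lw\|_{H^j}+\|w\|\big),
\]
with $C_j$ independent of $t_0\ge2$.
\end{lemma}

\begin{proof}
Let $j=0$, and first freeze the coefficients in $(t,y)$, including $\eps$. The Fourier transform in $(t,y)$ turns $\mathcal Lw=g$ into
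\[
(\lambda-\eps^{-1}\Delta_y)\hat w=\hat g\quad\text{on }F,\qquad\lambda=\sqrt{-1}\tau+|\xi|^2,
\]
where $|\xi|^2$ is the symbol of $-\Delta_{\omega_\infty}$. By Gauduchon's theorem \cite{Gau77}, $F$ has a volume form for which every function $\Delta_yv$ has mean zero. For this volume form,
\[
-\operatorname{Re}\langle\Delta_yv,v\rangle\ge c\|dv\|^2,\qquad|\langle\Delta_yv,v\rangle|\le C\|dv\|^2 .
\]
The first inequality follows by integrating $\Delta_y|v|^2$. For the second, subtract the mean of $v$, integrate by parts and use the Poincar\'e inequality. So $-\langle\Delta_yv,v\rangle$ lies in a sector of half-angle less than $\pi/2$. Since $\operatorname{Re}\lambda\ge0$,
\[
|\lambda|\|\hat w\|^2+\eps^{-1}\|Z\hat w\|^2\le C\|\hat g\|\|\hat w\| .
\]
This bounds $|\lambda|\|\hat w\|$ and $|\xi|\eps^{-1/2}\|Z\hat w\|$ by $C\|\hat g\|$. The equation then bounds $\eps^{-1}\|\Delta_y\hat w\|$, and the elliptic estimate on $F$ bounds $\eps^{-1}(\|Z^2\hat w\|+\|Z\hat w\|)$. Thus $\|\cD w\|\le C\|g\|$ for the frozen operator.

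On a small set in $(t,y)$ of fixed size, freezing changes $\mathcal Lw$ by a small multiple of $|\cD w|$. Use a partition of unity in $(t,y)$ by such sets. The commutators are absorbed by
\[
\|\nabla w\|+\eps^{-1/2}\|Zw\|\le\delta\|\cD w\|+C\delta^{-1}\|w\| .
\]
This proves the case $j=0$.

For $j\ge1$, let $W$ be a product of $j$ fields among $\partial_t,\nabla,Z$. Then $[\mathcal L,W]w$ and $[\cD,W]w$ are regular combinations of the derivatives of $\cD w$ of order less than $j$. Also
\begin{equation}\label{low}
\|w\|_{H^j}\le C\big(\|\cD w\|_{H^{j-1}}+\|w\|\big).
\end{equation}
Apply the case $j=0$ to $Ww$ and use induction.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
The assertions about $\psi$ were proved in Section 3. We show by induction on $j$ that $\cD u\to0$ in $H^j$ on $[t_0-1,t_0+1]\times B''\times F$, as $t_0\to\infty$, for every ball $B''\Subset B'$. The case $j=0$ follows from Proposition \ref{C2}.

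Let $j\ge1$ and $B''=B_R$. For $s\in[\frac12,1]$, put $G_s=[t_0-s,t_0+s]\times B_{sR}\times F$ and $N(s)=\|\cD u\|_{H^j(G_s)}$. The Moser product and composition inequalities give
\[
\|\mathcal N(\cD u)\|_{H^j(G_s)}\le C_j\big(\sqrt{\eps_0}+\|\cD u\|_{L^\infty(G_1)}\big)N(s)=o(1)N(s).
\]
By the induction hypothesis and \eqref{low}, which also holds on $G_1$, both $\|u\|_{H^j(G_1)}$ and $\|\mathcal R\|_{H^{j-1}(G_1)}$ tend to zero.

Let $s<s'$, and apply Lemma \ref{L2} to $\zeta u$, where $\zeta(t,y)$ is a cutoff between $G_s$ and $G_{s'}$. The commutator $[\mathcal L,\zeta]u$ involves only $u$ and $\nabla u$. Hence
\[
N(s)\le o(1)N(s')+C(s'-s)^{-j-2}\big(\|\nabla u\|_{H^j(G_{s'})}+o(1)\big).
\]
Interpolation in $y$ gives $\|\nabla u\|_{H^j(G_{s'})}\le\delta N(s')+C\delta^{-1}\|u\|_{H^j(G_{s'})}$. Taking $\delta=c(s'-s)^{j+2}$, we find
\[
N(s)\le\tfrac12N(s')+o(1)(s'-s)^{-2j-4},
\]
where $o(1)$ is uniform in $s,s'$. Since $N(1)<\infty$, iteration along $s_i=1-\frac12\vartheta^i$, with $\vartheta<1$ close to $1$, gives $N(\frac12)\to0$. A covering argument completes the induction.

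By Sobolev embedding, $\cD u\to0$ with all derivatives in $(t,y,x)$. So the matrix of $\omega-\omega_\infty-\eps\eta=dd^cu$ in our frame tends to zero smoothly. This proves (1) and (2). Finally, \eqref{flow} and \eqref{ueq} give
\[
\Ric^C(\omega)=-\omega-\partial_t\omega=-\omega_\infty-dd^c(u+\dot u).
\]
Since $\cD\dot u=\partial_t\cD u+O(|\cD u|)\to0$, this proves (3).
\end{proof}

\section{Diameter estimates and Gromov-Hausdorff convergence}

We assume $m=1$ until the final proof, so that $Y$ is a smooth curve and $D$ is finite. Times are assumed large, and $C$ may also change in exponents. Our goal is the following estimate, which holds across the singular fibers.

\begin{proposition}\label{holder}
There is $\gamma>0$ such that, for all $x,x'\in X$,
\[
d_t(x,x')\le Cd_0(x,x')^{\gamma/2}+Ct^Ce^{-t/2}.
\]
\end{proposition}

We need a Skoda estimate on the fibers that loses only a power of a logarithm. Convexity of toric averages is used in a similar way in \cite{Li24}.

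\begin{lemma}\label{skoda}
Let $y\in Y^\circ$ and $L=2+|\log\operatorname{dist}(y,D)|$, with $L=2$ if $D=\emptyset$. If $v$ is a continuous $\omega_0$-psh function on $F_y$ with $\max v=0$, then
\[
\Vol_{\omega_0|_{F_y}}\{v<-sL^C\}\le CL^Ce^{-cs}\qquad(s>0).
\]
\end{lemma}

\begin{proof}
Away from $D$ this is the usual uniform Skoda estimate. Let $y$ be a coordinate centered at a point of $D$. On a log resolution of the singular fiber, take finitely many unit polydiscs in which $y=z_1^{a_1}\cdots z_p^{a_p}$, such that the polydiscs of radius $1/2$ cover all nearby fibers.

Put $z_i=e^{\zeta_i}$ for $i\le p$. In each chart, $F_y$ has boundedly many components. Each is a product $\Sigma=P\times\mathbb T^{p-1}\times\mathbb D^{n-p}$, where $\mathbb T^{p-1}$ is a compact torus and
\[
P=\Big\{\xi=\operatorname{Re}\zeta:\ \xi_i<0,\ \sum a_i\xi_i=\log|y|\Big\}
\]
is a simplex of diameter at most $CL$. The flat metrics in the coordinates $(\zeta,z_{p+1},\dots,z_n)$ dominate $c\,\omega_0$, and are uniformly equivalent on the overlaps of the charts.

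Let $\Sigma'\subset\Sigma$ be the part where all $|z_i|\le2/3$, and let $P'$ be its image in $P$. Suppose that $\sup_{\Sigma'}v\ge-K$ with $K\ge1$. The function $v'=v+C(|z|^2-n)$ is psh and nonpositive on $\Sigma$. Therefore
\[
M(\xi)=\sup\{v':\operatorname{Re}\zeta=\xi,\ |z_i|\le2/3\text{ for }i>p\}
\]
is convex and nonpositive on $P$. Given $\xi,\xi'\in P'$, the segment from $\xi'$ to $\xi$ extends a fixed distance beyond $\xi$ inside $P$. Convexity gives $M(\xi')\ge CL\,M(\xi)$, so $M\ge-CKL$ on $P'$.

A fixed neighborhood of $\{\xi'\}\times\mathbb T^{p-1}\times\overline{\mathbb D}{}^{\,n-p}_{2/3}$ is a connected manifold that does not depend on $y$ or $\xi'$. On it, $v'/(KL)$ lies in a compact family of psh functions. By Skoda's theorem, $e^{-cv/(KL)}$ has bounded integral on the flat ball of radius $c$ about any point of $\Sigma'$.

If two pieces meet at a point of both half-size polydiscs, it follows that the second piece satisfies our hypothesis with $CKL$ in place of $K$. Since $F_y$ is connected and there are boundedly many pieces, all of them satisfy it with $K=L^C$. Finally, $F_y$ is covered by $CL^n$ of these balls.
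\end{proof}

\begin{proof}[Proof of Proposition \ref{holder}]
\textbf{Step 1.} Near a singular fiber, the \L ojasiewicz inequality gives $|df|_{\omega_0}\ge c|y|^{1-\gamma}$ for some $\gamma\in(0,1/2)$. Choose $\psi_0\in C^\infty(Y^\circ)$ equal to a small multiple of $|y|^{2\gamma}$ near each point of $D$, such that $\alpha_0=\omega_Y+dd^c\psi_0\ge\omega_Y/2$. Then $\tr_{\omega_0}\alpha_0\ge c$ on $X^\circ$.

Let $\overline\vp$ and $\underline\vp$ be the maximum and the minimum of $\vp$ on the fibers. They are continuous, since $f$ is open and proper. We claim that on $Y^\circ$, for some $C_1\ge1$,
\begin{equation}\label{subsuper}
dd^c\overline\vp\ge-(1-\eps)\omega_Y-C_1\eps\alpha_0,\qquad dd^c\underline\vp\le C\alpha_0 .
\end{equation}
For the first inequality, restrict $\vp$ to a local holomorphic section through a maximum point on a fiber, $\omega_0$-orthogonal to the fiber at that point. This restriction supports $\overline\vp$ from below, and at that point $\omega_0\le C_1\alpha_0$ along the section.

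For the second, let $q$ touch $\underline\vp$ from below, with $\alpha=(1-\eps)\omega_Y+dd^cq\ge0$ at the point of contact. At some point of the fiber, $\omega\ge\alpha+\eps\omega_0$. Then $\eps^{n-1}\alpha\wedge\omega_0^{n-1}\le\omega^n\le C\eps^{n-1}\omega_0^n$, so $\alpha\le C\alpha_0$. Both inequalities extend across $D$, since the functions are bounded.

By \eqref{subsuper}, the function $(1-C_1\eps)(\overline\vp+C_1\eps\psi_0)$ is $(1-\eps)\omega_Y$-psh. Fix a time interval $[t_1,T]$, with $t_1$ large and independent of $T$. Apply the heat semigroup of $\omega_Y$ to this function for a very short fixed time. We get $\phi$, smooth in $y$ and uniformly Lipschitz in $t$, with
\begin{equation}\label{phi}
|\phi-\overline\vp|\le C\eps,\qquad\hat\omega_t+dd^c\phi\ge\eps\omega_0 .
\end{equation}

\textbf{Step 2.} We claim that
\begin{equation}\label{fibosc}
\delta_t:=\max(\overline\vp-\underline\vp)\le Ct^C\eps .
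\end{equation}
Following the idea of \cite{Blo11}, apply Lemma \ref{abp} to $w=\vp-\phi$, with $a=c\eps$, in a coordinate ball of fixed size about its minimum point. Where $D^2w\ge-2aI$, we have $\omega\ge\eps\omega_0/2$. The bound on $\omega^n$ then gives $dd^cw\le\omega\le C\omega_0$. So we may take $M=C/\eps$. Thus $\overline\vp-\vp\ge\delta_t-C\eps$ on a set $\Gamma$ of volume at least $c\eps^{2n}$.

For a large fixed $A$, at least half of $\Gamma$ lies over $\{\operatorname{dist}(y,D)\ge\eps^A\}$. There $|df|\ge c\eps^A$. Apply Lemma \ref{skoda} to $(\vp-\overline\vp)/\eps$, with $s$ a large multiple of $t$. By the coarea formula, the part of this region where $\overline\vp-\vp>Ct^C\eps$ has volume $o(\eps^{2n})$. This proves \eqref{fibosc}.

Let $\mathcal A_r$ denote averaging over coordinate discs of radius $r$ in $Y$. By \eqref{subsuper} and the H\"older continuity of $\psi_0$,
\[
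\mathcal A_r\underline\vp-Cr^{2\gamma}\le\underline\vp\le\overline\vp\le\mathcal A_r\underline\vp+\delta_t+Cr^{2\gamma}.
\]
The function $\mathcal A_r\underline\vp$ is $(C/r)$-Lipschitz. Taking $r=c\,d_0(x,x')^{1/2}$, we obtain
\begin{equation}\label{modulus}
|\vp(x)-\vp(x')|\le Cd_0(x,x')^\gamma+C\delta_t .
\end{equation}

\textbf{Step 3.} We claim that
\begin{equation}\label{crude}
\omega(t)\le\exp(Ct^C)\,\omega_0 .
\end{equation}
Put $S=e^t\tr_{\omega_0}\omega$. Rewritten for the normalized flow, \cite[Proposition 3.1]{TW15} gives, where $S\ge1$,
\[
(\partial_t-\Delta_\omega)\log S\le\frac{C_2}S|\partial\log S|_\omega(\tr_\omega\omega_0)^{1/2}+C_2\tr_\omega\omega_0 .
\]
By \eqref{phi} and \eqref{fibosc}, there is a constant $C_T$ such that $w=(\vp-\phi)/\eps+C_T$ satisfies $1\le w\le CT^C$ on $[t_1,T]$. Also $(\partial_t-\Delta_\omega)w\ge\tr_\omega\omega_0-Ce^t$, where time derivatives are understood as Dini derivatives.

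Following Phong-Sturm \cite{PS10} and \cite{TW15}, consider $H=\log S-Aw+1/w$ with $A=C_2+2$. Suppose that its maximum is attained at a time $t>t_1$, at a point where $S\ge1$. There $\partial\log S=(A+w^{-2})\partial w$. The term $1/w$ contributes $-2|\partial w|_\omega^2/w^3$, which absorbs the gradient term. We get
\[
0\le\Big(\frac{Cw^3}{S^2}-2\Big)\tr_\omega\omega_0+Ce^t .
\]
So either $S^2\le Cw^3$, or $\tr_\omega\omega_0\le Ce^t$. In the second case, $\omega^n\le C\eps^{n-1}\Omega$ gives $\tr_{\omega_0}\omega\le C$. In all cases $\log S\le CT$ at the maximum point. Hence $\log S\le CT^C$ everywhere, which is \eqref{crude}.

\textbf{Step 4.} We finish with the Morrey-type argument of Y.~Li \cite{Li21}. Let $d=d_t(x,\cdot)$. In a coordinate chart, $|\nabla d|^2\le C(C+\Delta\vp)$ almost everywhere. Integrating against a cutoff function, we find that on any ball $B_r$
\[
r^{2-2n}\int_{B_r}|\nabla d|^2\le Cr^2+C\osc_{B_{2r}}\vp\le C(r^\gamma+\delta_t),
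\]
by \eqref{modulus}. By the Poincar\'e inequality, the averages of $d$ on $B_r$ and on any ball of radius $r/2$ inside it differ by at most $C(r^{\gamma/2}+\delta_t^{1/2})$.

Sum this over dyadic balls about $x$ and about $x'$, from a radius comparable to $d_0(x,x')$ down to $\exp(-t^{C'})$, with $C'$ large. There are at most $Ct^{C'}$ terms. On the last balls, \eqref{crude} bounds the oscillation of $d$ by $e^{-t}$. Together with \eqref{fibosc}, this proves the proposition.
\end{proof}

\begin{proof}[Proof of Theorem \ref{GH}]
When $m=1$, letting $t\to\infty$ in \eqref{subsuper} gives $\omega_\infty\le C\alpha_0$. So small punctured discs about the points of $D$ have small $d_\infty$-diameter, and the completion of $(Y^\circ,d_\infty)$ is $Y$ with its usual topology. When $D=\emptyset$ this is clear. In both cases, $d_t(x,x')$ is uniformly small when $d_0(x,x')$ is small and $t$ is large. This follows from Proposition \ref{holder} if $m=1$, and from Theorem \ref{main} if $D=\emptyset$.

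For the upper bound on $d_t$, it therefore suffices to consider $x,x'$ in a fixed finite subset of $X^\circ$. An almost minimizing path in $Y^\circ$ from $f(x)$ to $f(x')$ lifts to a path from $x$ to $x'$, since the fibers are connected. By Theorem \ref{main}, the $\omega(t)$-length of the lift tends to the $\omega_\infty$-length of the path. Hence $d_t\le d_\infty\circ(f\times f)+o(1)$ uniformly.

For the lower bound, surround the points of $D$ by disjoint discs of $d_\infty$-diameter at most $\delta$. Outside their preimages, $\omega(t)\ge(1-o(1))\omega_\infty$. Project a minimizing $\omega(t)$-geodesic to $Y$. For each disc in turn, discard the portion between the first entry and the last exit. This gives
\[
d_\infty(f(x),f(x'))\le(1+o(1))\,d_t(x,x')+\delta\cdot\#D .
\]
Let $t\to\infty$ and then $\delta\to0$. Since $f$ is surjective, the Gromov-Hausdorff convergence follows.
\end{proof}

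\end{document}
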